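\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\Dt}{\mathrm D_t}
\newcommand{\n}{n_{\rm e}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ms}{\mathscr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\Large\bf From Newton's Laws to Water Waves and Two-Phase Navier--Stokes Flows:
the quasi-neutral limit with a free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ point charges of two species, which repel each other by the exact Coulomb force and are held by a strong external potential. We prove that in the quasi-neutral regime, as $N\to\infty$ and the mass ratio vanishes, the heavy species obeys the free boundary incompressible Euler equations. A short range repulsion between unlike particles produces surface tension. The convergence holds for well-prepared data in dimensions two and three, with a rate, as long as the fluid solution is smooth. Vorticity, overhanging waves, drops and uneven bottoms are allowed, and a sign condition on the pressure is needed only in the absence of surface tension. When a friction between neighboring particles is added, we obtain, for any mass ratio, the two-phase Navier--Stokes equations with surface tension.
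\end{abstract}

\noindent{\small{\bf Key words.} Water waves. Free boundary Euler equations. Two-phase flows. Surface tension. Coulomb systems. Quasi-neutral regime. Modulated energy.}

\medskip
\noindent{\small{\bf 2020 MSC Subject Classification.} 35Q70, 35R35, 76B45, 76D45, 82C22, 82D10.}

\section{Introduction}

\subsection{A mixture of charged particles in a confining potential}

Let $\X$ be $\R^d$ or a flat torus of dimension $d$, with $d\in\{2,3\}$. This paper concerns the behavior, for large $N$ and small $\eps$, of the Hamiltonian system
\begin{equation}\tag{N}\label{N}
\dot x_i=v_i,\qquad
m_i\dot v_i=-m_i\nabla G(x_i)
-\frac1\eps\Big(\nabla\Phi_{\rm ext}(x_i)+\frac1N\sum_{j\ne i}\nabla\Gamma(x_i-x_j)\Big)
-\frac\sigma N\sum_{j\not\sim i}\nabla K(x_i-x_j),
\end{equation}
where $1\le i\le N$. All particles carry the same charge. Those with $i\in I_h$ are \emph{heavy}, with $m_i=1$. Those with $i\in I_l$ are \emph{light}, with $m_i=\mu\in(0,1]$. The notation $j\not\sim i$ means that $i$ and $j$ are of different species. The kernel $\Gamma$ is the Green function of $-\Delta$ on $\X$, $\Phi_{\rm ext}$ is the confining potential, and $G\in C_c^\infty(\X)$ is the potential of gravity. Finally $\sigma\ge0$ is fixed, and $K$ is a repulsion of range $\ell\le1$:
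\begin{equation}\label{K}
K(x)=\ell^{-d-1}J(x/\ell),\qquad J(z)=\frac{c_\beta}{(1+|z|^2)^{\beta/2}},\qquad
\beta>d+2,\qquad \int_{\R^d}J(z)(z_d)_+\ud z=1 .
\end{equation}
On a torus, $K$ is periodized and $|x|$ denotes the distance to the origin. For $\sigma=0$, \eqref{N} describes a two-component non neutral plasma. Such mixtures are produced in magnetized traps, for instance with antiprotons and electrons, and the two species are observed to separate \cite{ALPHA,ATRAP}.

We denote the densities of the two species by
\[
\rho=\frac1N\sum_{i\in I_h}\delta_{x_i},\qquad \eta=\frac1N\sum_{i\in I_l}\delta_{x_i}.
\]
When $\eps$ is small, the electrostatic energy forces $\rho+\eta$ to stay close to the equilibrium density $\n$ of the trap, which fills a bounded domain $\Omega$. It does not prescribe how $\Omega$ is shared between the species. Suppose that the heavy particles occupy a region $L_t\subset\Omega$, the liquid, separated by a surface $S_t$ from the light ones, the gas. If $\mu$ is small the gas has almost no inertia and cannot sustain a pressure gradient. The repulsion $K$ gives the interface the energy $\sigma\int_{S_t}\n^2$. One thus expects the velocity $V$ of the liquid to solve
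\begin{equation}\tag{FE}\label{FE}
\left\{\begin{array}{ll}
\partial_tV+V\cdot\nabla V+\nabla p=-\nabla G,\qquad \nabla\cdot(\n V)=0\quad&\text{in }L_t,\\[1mm]
V\cdot\nu=0&\text{on }\partial L_t\cap\partial\Omega,\\[1mm]
p=\sigma(\n\kappa+2\partial_\nu\n)&\text{on }S_t,\\[1mm]
S_t\text{ moves with the velocity }V.
\end{array}\right.
\end{equation}
Here $\nu$ is the outward normal to $L_t$ and $\kappa$ is the sum of the principal curvatures. When $\n$ is constant in $\Omega$, as for harmonic traps, \eqref{FE} is the free boundary incompressible Euler system with the Young--Laplace law. This includes the gravity and gravity--capillary water wave problems; see \cite{Wu,Lannes,CS,IPTT} for the Cauchy theory. In general \eqref{FE} is the Lake Equation with a free surface.

For a single species, the passage from Vlasov--Poisson to incompressible Euler is due to Brenier \cite{Bre}, who introduced the modulated energy method; see also \cite{Mas}. Barr\'e, Chiron, Goudon and Masmoudi \cite{BCGM} treated a trapped plasma with finite charge, and obtained the Euler and Lake equations in the fixed domain $\Omega$. Building on \cite{Ser}, Han-Kwan and Iacobelli \cite{HKI} and Rosenzweig \cite{Ros} reached the Euler equations on the torus directly from Newton's laws. Rosenzweig and Serfaty \cite{RS} did the same in a trap, under the condition $\eps N^{2/d}\to\infty$. We refer to \cite{Survey} for a review and to \cite{BCY} for magnetized systems. In all these works the fluid fills a domain which is known in advance. The derivations of fluid equations for gases, such as \cite{OVY,DHM}, involve no interface either. For kinetic mixtures with a repulsion between unlike particles, the motion of a sharp interface was obtained by formal expansions in \cite{BELM}.

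We prove two convergence results.
\begin{itemize}
\item The system \eqref{N} converges to \eqref{FE}, with or without surface tension.
\item With a friction between neighboring particles, and for a fixed mass ratio, it converges to the Navier--Stokes equations for two immiscible fluids with surface tension.
\end{itemize}
To our knowledge, neither of these free boundary problems had been derived from a system of particles with pair interactions.

\subsection{Statement of the results}

We assume that $\Phi_{\rm ext}\in C^{1,1}_{\rm loc}(\X)$ has a regular equilibrium, in the following sense.
\begin{itemize}
\item[(H)] There are a bounded smooth open set $\Omega\subset\X$, a constant $C_*$, and a probability density $\n$ which is smooth and positive on $\overline\Omega$ and zero elsewhere, such that $\Phi_{\rm e}=\Phi_{\rm ext}+\Gamma\star\n-C_*$ vanishes on $\overline\Omega$ and is smooth and positive outside $\overline\Omega$. On the outer side of $\partial\Omega$, the quotient $\Phi_{\rm e}/\dist(\cdot,\Omega)^2$ is smooth and positive up to $\partial\Omega$.
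\end{itemize}
This is the $C^\infty$ version of the setting of \cite[Sections 2 and 3.1]{BCGM}. It covers the quadratic potentials, for which $\Omega$ is an ellipsoid. Any smooth pair $(\Omega,\n)$ can be realized, by choosing $\Phi_{\rm e}$ first. Periodic water waves correspond to a layer $\Omega=\{b(x_1,\dots,x_{d-1})<x_d<h\}$ in a torus, with $\n$ constant and $G=gx_d$ in $\Omega$. We write $\ud\n$ for $\n\ud x$.

By a \emph{smooth solution} of \eqref{FE} on $[0,T]$ we mean the following. The set $S_t\subset\Omega$ is a nonempty compact hypersurface without boundary, smooth in space and time. It separates the open set $L_t$ from $\Omega\setminus\overline{L_t}$, and $(V,p)$ is $C^\infty$ up to the boundary. We also require the gas region $\Omega\setminus\overline{L_t}$ to be connected. By Lemma~\ref{l:ext}, $(V,p)$ has a smooth compactly supported extension $(U,P)$ to $[0,T]\times\X$ with
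\begin{equation}\label{U}
\nabla\cdot(\n U)=0\ \text{ in }\Omega,\qquad U\ \text{ tangent to }\partial\Omega .
\end{equation}
We fix such an extension.

For a signed measure $\alpha$, let $\|\alpha\|_*$ be the supremum of $\int\psi\ud\alpha$ over the $1$-Lipschitz functions $\psi$ with $|\psi|\le1$. We set $q=\rho+\eta-\n$ and
\begin{equation}\label{F}
\ms F=\frac12\iint_{x\ne y}\Gamma(x-y)\ud q(x)\ud q(y)+\frac{\ln N}{8\pi N}\one_{d=2}+C_0N^{-2/d}.
\end{equation}
The constant $C_0$, fixed in Lemma~\ref{l:coul}, ensures that $\ms F\ge N^{-2/d}$. The modulated kinetic energy, the electrostatic energy and the energy of the interface are
\[
\ms K=\frac1{2N}\sum_im_i|v_i-U(t,x_i)|^2,\qquad
\ms C=\frac1\eps\Big(\ms F+\int\Phi_{\rm e}\ud(\rho+\eta)\Big),\qquad
\ms P=\iint K(x-y)\ud\rho(x)\ud\eta(y).
\]
With $\ms A(t)=\int_{S_t}\n^2$, we measure the distance between the particles and the fluid by
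\[
\ms E(t)=\ms K+\ms C+\sigma|\ms P-\ms A|+\|\rho-\one_{L_t}\n\|_* .
\]
If $\sigma=0$ the range $\ell$ plays no role, and we put $\ell=0$ in all the estimates.

\begin{theorem}\label{t:euler}
Assume {\rm(H)} and let $(L_t,V,p)$ be a smooth solution of \eqref{FE} on $[0,T]$. If $\sigma=0$, assume also that for some $c>0$
\begin{equation}\label{RT}
p(t,x)\ge c\,\dist(x,S_t)\qquad\text{for }x\in L_t,\ 0\le t\le T.
\end{equation}
There exist $c_0,C>0$ with the following property. Let $N\ge2$ and $0<\eps,\mu\le1$. If $\sigma>0$, let
\begin{equation}\label{scale}
\ell\le c_0,\qquad \eps\le c_0\,\ell^{d+3}.
\end{equation}
Then every solution of \eqref{N} with $\ms E(0)\le1$ satisfies
\begin{equation}\label{main}
\sup_{0\le t\le T}\ms E(t)\le C\big(\ms E(0)+\eps+\mu+\ell\big)^{1/2}.
\end{equation}
In particular, if the right-hand side tends to $0$, then uniformly on $[0,T]$:
\begin{itemize}
\item[i)] $\rho\to\one_{L_t}\n$ and $\eta\to\one_{\Omega\setminus L_t}\n$ in the norm $\|\cdot\|_*$;
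\item[ii)] $\frac1N\sum_{i\in I_h}\delta_{(x_i,v_i)}$ converges weakly to $\one_{L_t}(x)\n(x)\,\delta_{v=V(t,x)}$;
\item[iii)] $\ms C\to0$ and, if $\sigma>0$, $\ms P\to\int_{S_t}\n^2$.
\end{itemize}
\end{theorem}

\begin{remark}
(i) The condition $\ms E(0)\to0$ implies $\eps N^{2/d}\to\infty$, which is the scaling of \cite{Ros,RS} for one species. Independent random positions give admissible data, with the loss of a logarithm when $d=2$; see Proposition~\ref{p:data}. No relation is imposed between $\mu$ and the other parameters. The light particles may have any velocities of size $o(\mu^{-1/2})$.

(ii) Condition \eqref{RT} means that the pressure is positive in the liquid, bottom included, and satisfies the Rayleigh--Taylor condition on $S_t$. It always holds for irrotational gravity waves over a flat bottom. Indeed, $-\Delta p=|\nabla V|^2$ in $L_t$ and $\partial_\nu p=g>0$ on the bottom, so the maximum principle and Hopf's lemma apply. These waves are thus obtained from Coulomb interactions alone.
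\end{remark}

We turn to viscous fluids. Let $\X=\Omega$ be a torus of volume one, with $\Phi_{\rm ext}=0$ and $\n=1$, and fix $\mu\in(0,1]$ and $\lambda>0$. We add to the force in \eqref{N} the friction
\begin{equation}\label{fric}
\frac{\lambda}{N\ell^2}\sum_jk_\ell(x_i-x_j)(v_j-v_i),\qquad k_\ell(x)=\ell^{-d}k(x/\ell),
\end{equation}
which has the form used in \cite{CuS} and conserves momentum. The function $k\ge0$ is smooth, radial, supported in the unit ball and positive on $\{|z|\le1/2\}$, with $\int k(z)z_1^2\ud z=2$. The limit is now
\begin{equation}\tag{NS}\label{NS}
\left\{\begin{array}{ll}
(\one_{L_t}+\mu\one_{\X\setminus L_t})(\partial_tV+V\cdot\nabla V+\nabla G)+\nabla p=\lambda\Delta V,\quad\nabla\cdot V=0\ &\text{in }\X\setminus S_t,\\[1mm]
{}[V]=0,\qquad\big[\lambda(\nabla V+\nabla V^T)-p\,\mathrm{Id}\big]\nu=\sigma\kappa\nu&\text{on }S_t,\\[1mm]
S_t=\partial L_t\text{ moves with the velocity }V,
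\end{array}\right.
\end{equation}
where $[\,\cdot\,]$ is the outer trace minus the inner one. A solution is called smooth if $S_t$ is smooth and nonempty and $(V,p)$ is $C^\infty$ up to $S_t$ from each side; see \cite{KPW} for the Cauchy problem. Neither phase needs to be connected. We define $\ms E$ with $U=V$.

\begin{theorem}\label{t:ns}
Let $\sigma>0$ and let $(L_t,V,p)$ be a smooth solution of \eqref{NS} on $[0,T]$. There exist $c_0,C>0$ such that, if $\ell\le c_0$ and $\eps\le c_0\ell^{2d+4}$, every solution of \eqref{N} with the friction \eqref{fric} and with $\ms E(0)\le1$ satisfies
\[
\sup_{0\le t\le T}\ms E(t)\le C\big(\ms E(0)+\ell\big)^{1/2}.
\]
If the right-hand side tends to $0$, the conclusions i)--iii) hold, and ii) holds for the light species too, with $\X\setminus L_t$ in place of $L_t$.
\end{theorem}

Like \cite{BCGM,RS}, both theorems concern cold, well-prepared data and smooth limits. They do not cover contact lines, nor two different viscosities, and we do not claim that the powers of $\ell$ are optimal.

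The main difficulty lies in the forces of the interface. They have size $\ell^{-2}$, their energy does not vanish, and nothing is known a priori about the geometry of the region occupied by the heavy particles. We transport a family of surfaces parallel to $S_0$ by the flow of $U$, and we count the \emph{inversions}: the pairs of neighboring particles in which the heavy one lies on a higher surface than the light one. Up to a term linear in $\rho$, which produces the curvature, $\ms P$ equals this count. The flow of $U$ preserves the order, so the variation of the count along $U$ is bounded by the count itself. A Poincar\'e inequality then shows that the inversions control the displacement of the interface, up to a weak norm. This is why no sign condition is needed when $\sigma>0$.

The algebraic identity behind this count is the calibration of nonlocal perimeters found by Cabr\'e \cite{Cab} and Pagliari \cite{Pag} for static problems. A relative entropy for sharp interfaces with surface tension was constructed by Fischer and Hensel \cite{FH}, to prove weak--strong uniqueness for viscous flows. Ifrim, Pineau, Tataru and Taylor \cite{IPTT} use the pressure to measure the distance between two free surfaces, as we do when $\sigma=0$.

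Section~\ref{s:static} contains the estimates at a fixed time. Section~\ref{s:dyn} proves Theorem~\ref{t:euler}, and its analog for the Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems. Section~\ref{s:ns} proves Theorem~\ref{t:ns}. The constants in $\lesssim$ and $O(\cdot)$ may depend on the fixed data and on the fluid solution. They never depend on $t,N,\eps,\ell,c_0$ or on the particles, and they depend on $\mu$ only in Section~\ref{s:ns}.

\section{The electrostatic energy and the energy of the interface}\label{s:static}

In this section the positions $x_i$ are arbitrary distinct points. We write $\Dt=\partial_t+U\cdot\nabla$ and we denote by $X_t$ the flow of $U$. It is bi-Lipschitz, preserves the measure $\n$, and maps $L_0$ onto $L_t$.

\subsection{The electrostatic energy}

The next lemma is known. It combines the commutator estimate of \cite{LS,Ser,Ros} with the bound on $\Phi_{\rm e}$ from \cite{BCGM}. We include a short proof, which truncates the kernel as in \cite{HRS}.

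\begin{lem}\label{l:coul}
If $C_0$ is large enough, then $\ms F\ge N^{-2/d}$ and
\begin{equation}\label{q}
\|q\|_*^2\lesssim\ms F\le\eps\ms C .
\end{equation}
If $U\in W^{2,\infty}(\X)$ has compact support and satisfies \eqref{U}, then $\ms C'=\sum_iU(x_i)\cdot\nabla_{x_i}\ms C$ satisfies $|\ms C'|\lesssim\ms C$.
\end{lem}

\begin{proof}
Let $a=N^{-1/d}$ and $b\in\{a,2a\}$. Let $g_s$ be the heat kernel of $\X$, and set
\[
Y_b=\int_0^\infty e^{-s/b^2}g_s\ud s,\qquad\Gamma_b=\Gamma-Y_b .
\]
Then $Y_b\ge0$ and $\int Y_b=b^2$. From $|x||\nabla g_s|\lesssim g_{4s}$ we get $|x||\nabla Y_a|\lesssim Y_{2a}$. The kernel $\Gamma_b$ has the symbol $|\xi|^{-2}(1+b^2|\xi|^2)^{-1}$ for $\xi\ne0$. It is Lipschitz, and smooth away from $0$. Its value at $0$ is $\frac1{4\pi b}+O(1)$ if $d=3$ and $-\frac{\ln b}{2\pi}+O(1)$ if $d=2$. Since $q$ has zero mass, $h=\Gamma_b\star q$ solves $-\Delta h+b^2\Delta^2h=q$, and
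\[
\|q\|_b^2:=\iint\Gamma_b(x-y)\ud q(x)\ud q(y)=\int\big(|\nabla h|^2+b^2|\Delta h|^2\big)\ud x .
\]
With $\ms Y_b=N^{-2}\sum_{i\ne j}Y_b(x_i-x_j)$, the first term of \eqref{F} equals
$\frac12\|q\|_b^2+\frac12\ms Y_b-\frac{\Gamma_b(0)}{2N}+O(a^2)$. So for $C_0$ large
\begin{equation}\label{Flow}
\ms F\ge\tfrac12\|q\|_b^2+\tfrac12\ms Y_b+a^2,\qquad b\in\{a,2a\}.
\end{equation}
From now on $h=\Gamma_a\star q$.

Let $\psi$ be a Lipschitz function supported in a fixed compact set, and let $\psi_a$ be its mollification at scale $a$. Then
\[
\int\psi\ud q=\int(\psi-\psi_a)\ud q+\int\big(\nabla\psi_a\cdot\nabla h+a^2\Delta\psi_a\Delta h\big)\ud x\lesssim\|\psi\|_{W^{1,\infty}}(a+\|q\|_a).
\]
Fix a smooth cut-off $0\le\vartheta\le1$ equal to $1$ on $\overline\Omega$. If $|\psi|\le1$, then $|\int(1-\vartheta)\psi\ud q|\le\int(1-\vartheta)\ud q=-\int\vartheta\ud q$. This removes the restriction on the support and proves \eqref{q}.

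By \eqref{U}, $\n U$ is divergence free in the whole of $\X$, so $\int U\cdot\nabla\Gamma\star q\ud\n=0$. Therefore
\[
\eps\ms C'=\frac12\iint_{x\ne y}(U(x)-U(y))\cdot\nabla\Gamma(x-y)\ud q(x)\ud q(y)+\int U\cdot\nabla\Phi_{\rm e}\ud(\rho+\eta).
\]
Near $\partial\Omega$, tangency gives $|U\cdot\nabla\dist(\cdot,\Omega)|\lesssim\dist(\cdot,\Omega)$. By (H) and the compact support of $U$, we get $|U\cdot\nabla\Phi_{\rm e}|\lesssim\Phi_{\rm e}$ everywhere. In the double integral we write $\Gamma=\Gamma_a+Y_a$. The part with $Y_a$ is $O(\ms Y_{2a}+a^2)$. The part with $\Gamma_a$ has a continuous integrand which vanishes on the diagonal. To bound it by $\|q\|_a^2$ we may thus mollify $q$, which does not increase $\|q\|_a$. For smooth $q$ it equals
\[
\int q\,U\cdot\nabla h\ud x=\int\big(\nabla h\cdot\nabla(U\cdot\nabla h)+a^2\Delta h\,\Delta(U\cdot\nabla h)\big)\ud x .
\]
The terms where $U$ is not differentiated form $\frac12U\cdot\nabla(|\nabla h|^2+a^2|\Delta h|^2)$, and we integrate them by parts. Since $\|\nabla^2h\|_{L^2}=\|\Delta h\|_{L^2}$, the result is $O(\|q\|_a^2)$. We conclude by \eqref{Flow}.
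\end{proof}

We now replace the particles by a concentration $\chi:\Omega\to[0,1]$. From \eqref{K}, in both geometries,
\begin{equation}\label{Kb}
K(x)\asymp\frac{\ell^{\beta-d-1}}{(\ell+|x|)^{\beta}},\qquad|\nabla^jK(x)|\lesssim\frac{K(x)}{(\ell+|x|)^j}.
\end{equation}
Hence the symmetric kernel $K'(x,y)=(U(x)-U(y))\cdot\nabla K(x-y)$ satisfies
\begin{equation}\label{Kprime}
|K'(x,y)|\lesssim K(x-y).
\end{equation}
We set $\ms P'=\iint K'\ud\rho\ud\eta$. We write $\ms P[\chi]$ and $\ms P'[\chi]$ for $\ms P$ and $\ms P'$ with $(\rho,\eta)$ replaced by $(\chi\n,(1-\chi)\n)$.

\begin{lem}\label{l:chi}
There is a measurable $\chi:\Omega\to[0,1]$ such that
\begin{gather*}
\|\rho-\chi\n\|_*+\|\eta-(1-\chi)\n\|_*\le\|q\|_*,\\
|\ms P-\ms P[\chi]|+|\ms P'-\ms P'[\chi]|\lesssim\ell^{-2}\|q\|_*+\ell^{-d-3}\|q\|_*^2 .
\end{gather*}
\end{lem}

\begin{proof}
By Kantorovich--Rubinstein duality, there is a transport plan from $\rho+\eta$ to $\n$ whose cost for $\min(|x-y|,2)$ is $\|q\|_*$. It sends $\rho$ and $\eta$ to two nonnegative measures with sum $\n$. Calling them $\chi\n$ and $(1-\chi)\n$ gives the first bound.

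Let $Z(x,y)$ be $K(x-y)$ or $K'(x,y)$. By \eqref{Kb}, $|\nabla_x^i\nabla_y^jZ|\lesssim\ell^{-i-j}K(x-y)$ for $i,j\in\{0,1\}$. Expand $\iint Z\ud\rho\ud\eta$ around $(\chi\n,(1-\chi)\n)$. The two linear terms are $O(\ell^{-2}\|q\|_*)$, because $\|K\|_{L^1}\lesssim\ell^{-1}$. The bilinear term is $O(\ell^{-d-3}\|q\|_*^2)$, because $\|K\|_\infty\lesssim\ell^{-d-1}$.
\end{proof}

\subsection{Counting the inversions}

Let $\varphi_0$ be a smooth function on $\X$ equal, near $S_0$, to the signed distance to $S_0$, negative in $L_0$. Take $r_0>0$ so small that this holds on $\{\dist(\cdot,S_0)\le3r_0\}$, and that this set is a tubular neighborhood contained in $\Omega$. Let $0\le\zeta_0\le1$ be smooth, equal to $1$ near $S_0$, and compactly supported in $\{\dist(\cdot,S_0)<r_0\}$. We define
\[
\varphi=\varphi_0\circ X_t^{-1},\qquad\zeta=\zeta_0\circ X_t^{-1},\qquad
A(x,y)=\zeta(x)\zeta(y)\sgn\big(\varphi(x)-\varphi(y)\big),
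\]
omitting the variable $t$. The count of inversions is
\[
\ms R[\chi]=\iint K(x-y)\big(1+A(x,y)\big)\chi(x)(1-\chi(y))\ud\n(x)\ud\n(y).
\]
Its integrand is nonnegative. Near $S_t$ only the pairs in the wrong order contribute, while far from $S_t$ all unlike pairs do. We also introduce the nonlocal curvature
\[
H_\ell(t,x)=-\int K(x-y)A(x,y)\ud\n(y).
\]
The flow preserves $A$ and $\n$, so $\Dt H_\ell=-\int K'(\cdot,y)A(\cdot,y)\ud\n(y)$. The kernels $KA$ and $K'A$ are antisymmetric, so their integrals against $\chi(x)\chi(y)\ud\n(x)\ud\n(y)$ vanish. With \eqref{Kprime} and $1+A\ge0$, this gives the two basic relations
\begin{equation}\label{calib}
\ms P[\chi]=\ms R[\chi]+\int\chi H_\ell\ud\n,\qquad
\Big|\ms P'[\chi]-\int\chi\,\Dt H_\ell\ud\n\Big|\lesssim\ms R[\chi].
\end{equation}

\begin{lem}\label{l:H}
Let $\varphi,\zeta$ be any smooth functions on $[0,T]\times\X$ such that $\zeta$ has compact support in $[0,T]\times\Omega$ and $\nabla\varphi\ne0$ on this support. Define $H_\ell$ as above, and set $\nu=\nabla\varphi/|\nabla\varphi|$ and $H=\n^{-1}\nabla\cdot(\zeta^2\n^2\nu)$, extended by zero. Then
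\[
\|H_\ell-H\|_{C^1([0,T]\times\X)}\lesssim\ell .
\]
\end{lem}

\begin{proof}
We work near a point of the support of $\zeta$. There is a smooth family of charts $\Psi_t$, defined and bi-Lipschitz on a closed ball $B\subset\R^d$, with $\varphi(t,\Psi_t(\alpha))=\alpha_d+\text{const}$. Let $x=\Psi_t(\alpha)$ with $\alpha\in\frac14B$. In the integral over $y$ we insert a cut-off which, in the chart, is supported inside $B$ and equals $1$ on $\frac12B$.

The remaining part, which includes the periodic images, is the integral of $\sgn(\varphi(y)-\varphi(x))$ against a kernel which is $O(\ell^{\beta-d-1})=O(\ell)$ with all its derivatives. It is $O(\ell)$ in $C^1$. Indeed, since $\nabla\varphi(y)\ne0$, a derivative falling on the sign can be written as a derivative in $y$ and integrated by parts.

In the main part we put $y=\Psi_t(\alpha+\ell z)$. It becomes $\zeta(x)F/\ell$, where
\[
F(t,\alpha,\ell)=\int J(Qz)\,b(t,\alpha+\ell z)\sgn(z_d)\ud z,\qquad Q=\int_0^1D\Psi_t(\alpha+s\ell z)\ud s,
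\]
and $b$ is smooth and supported inside $B$. On the support of the integrand, $|Qz|\asymp|z|$. A derivative in $(t,\alpha)$ thus costs a bounded factor, and a derivative in $\ell$ costs a factor $|z|$. Since $\int|z|^2J<\infty$, the functions $F$ and $\nabla_{t,\alpha}F$ have two bounded derivatives in $\ell\in[0,1]$. They vanish at $\ell=0$, because $J$ is even. Hence $H_\ell$ converges in $C^1$ at the rate $\ell$.

It remains to compute the limit at a given point $(t,x)$. Let $g=\zeta\n$ and choose the axes so that $\nu(x)=e_d$. Up to the periodic images,
\[
H_\ell(x)=\frac{\zeta(x)}\ell\int J(z)\,g(x+\ell z)\sgn\big(\varphi(x+\ell z)-\varphi(x)\big)\ud z .
\]
The contribution of $g(x+\ell z)-g(x)$ tends to $\zeta\,\partial_\nu g\int J|z_d|=2\zeta\,\partial_\nu g$. In the contribution of $g(x)$ we subtract $\sgn(z_d)$, whose integral is zero. The level set through $x$ is locally a graph $\{x+(y',f(y'))\}$, with $f(0)=0$, $\nabla f(0)=0$ and $\Delta f(0)=-\nabla\cdot\nu$. By dominated convergence, for a small fixed $c>0$,
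\[
-\frac2\ell\int_{|z'|<c/\ell}\int_0^{f(\ell z')/\ell}J(z',s)\ud s\ud z'\longrightarrow(\nabla\cdot\nu)\int_{\R^{d-1}}J(z',0)z_1^2\ud z' ,
\]
and the region $|z|\ge c/\ell$ contributes $O(\ell)$. In polar coordinates, the last integral and $\int J(z)(z_d)_+\ud z$ both equal $|B_{\R^{d-1}}(0,1)|\int_0^\infty J(re_1)r^d\ud r$. So it equals $1$, and the limit is $\zeta(g\,\nabla\cdot\nu+2\partial_\nu g)=H$.
\end{proof}

For our choice of $\varphi$ and $\zeta$, we have $H=\n\kappa+2\partial_\nu\n$ on $S_t$. So $\sigma H-P$ vanishes on $S_t$, and so does $\Dt(\sigma H-P)$, because $S_t$ moves with $U$. Thus
\begin{equation}\label{YL}
|\sigma H-P|+|\Dt(\sigma H-P)|\lesssim\dist(\cdot,S_t).
\end{equation}
The divergence theorem and the invariance of $\n$ give
\begin{equation}\label{area}
\ms A=\int_{L_t}H\ud\n,\qquad\frac{\mathrm d\ms A}{\mathrm dt}=\int_{L_t}\Dt H\ud\n .
\end{equation}

\subsection{A Poincar\'e inequality}

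In view of \eqref{YL}, we have to control the weighted volume
\[
\ms V[\chi]=\int|w|\dist(x,S_t)\ud\n,\qquad w=\chi-\one_{L_t}.
\]
It is essential that the constant in front of $\ms R$ below can be taken small.

\begin{lem}\label{l:poinc}
For every $\delta>0$ there exist $C_\delta,\ell_\delta>0$ such that, for $\ell\le\ell_\delta$, $t\in[0,T]$ and every measurable $\chi:\Omega\to[0,1]$,
\[
\ms V[\chi]\le\delta\,\ms R[\chi]+C_\delta\big(\|w\n\|_*^2+\ell\big).
\]
\end{lem}

\begin{proof}
By \eqref{Kb}, composition with $X_t$ changes each term by a bounded factor. We may thus assume $t=0$. On $\Omega$, let $\hat\varphi=\mp\min(\dist(\cdot,S_0),2r_0)$, with the minus sign in $L_0$, and let
\[
\Theta(x,y)=\tfrac12\big(1+\sgn(\hat\varphi(x)-\hat\varphi(y))\big),\qquad\sgn0=0 .
\]
Let $r$ be small and $\ell\le r$. Take a smooth even function $0\le\psi_r\le1$, supported in $\{|x|<r\}$ and equal to $1$ on $\{|x|\le r/2\}$. We bound from above and from below the count of inversions at the larger scale $r$,
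\[
I=\iint\psi_r(x-y)\Theta(x,y)\chi(x)(1-\chi(y))\ud\n(x)\ud\n(y).
\]
The implicit constants below do not depend on $r$.

\emph{Step 1: $\chi$ is almost a characteristic function.} For $s,s'\in[0,1]$ we have $s(1-s)\le s(1-s')+s'(1-s)$. Moreover $K\star\n\gtrsim\ell^{-1}$ on $\Omega$. Since $H_\ell$ is bounded, \eqref{calib} gives
\begin{equation}\label{binary}
\int\chi(1-\chi)\ud\n\lesssim\ell\,\ms P[\chi]\lesssim\ell\,(\ms R[\chi]+1).
\end{equation}

\emph{Step 2: upper bound.} Every point of $\overline\Omega$ has a neighborhood in $\overline\Omega$ of the form $\Psi(B)$, where $B\subset\R^d$ is a closed box, $\Psi$ is bi-Lipschitz, and one of the following holds:
\begin{itemize}
\item[a)] $\Psi(B)\subset\{\dist(\cdot,S_0)<2r_0\}$ and $\varphi_0(\Psi(\alpha))=\alpha_d$;
\item[b)] $\Psi(B)\subset\{\dist(\cdot,S_0)>r_0\}$.
\end{itemize}
Fix a finite cover by the relative interiors of such sets. For $r$ small, any two points of $\Omega$ at distance less than $r$ lie in one of them.

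Let $x=\Psi(\alpha)$ and $y=\Psi(\alpha')$, with $|x-y|<r$ and $\Theta(x,y)>0$. Put $M=\lceil r/\ell\rceil$ and $\alpha^j=\alpha'+\frac jM(\alpha-\alpha')$. In case a), $\varphi_0(\Psi(\alpha^j))$ is nondecreasing in $j$. In case b), $\zeta_0=0$ on $\Psi(B)$. In both cases $1+A\ge1$ at the pair $(\Psi(\alpha^{j+1}),\Psi(\alpha^j))$. These two points are at distance $O(\ell)$, so $K\gtrsim\ell^{-d-1}$ at this pair. For $s,s'\in[0,1]$,
\[
(s-s')_+\le s(1-s')\le(s-s')_++s(1-s).
\]
Hence, with $\tilde\chi=\chi\circ\Psi$,
\[
\chi(x)(1-\chi(y))\le\chi(x)(1-\chi(x))+\sum_{j=0}^{M-1}\tilde\chi(\alpha^{j+1})\big(1-\tilde\chi(\alpha^j)\big).
\]
The linear map $(\alpha,\alpha')\mapsto(\alpha^{j+1},\alpha^j)$ has Jacobian $M^{-d}$. The integral of each term of the sum is therefore $O(M^d\ell^{d+1}\ms R[\chi])$. Summing over $j$ and over the charts, and using \eqref{binary} and $\ell\le r$, we find
\begin{equation}\label{Iup}
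I\lesssim r^{d+1}\ms R[\chi]+r^d\ell .
\end{equation}

\emph{Step 3: lower bound.} We insert $\chi=\one_{L_0}+w$ in $I$. We have $w\le0$ in $L_0$ and $w\ge0$ outside. Also $\Theta=0$ on $L_0\times(\Omega\setminus L_0)$, and $\Theta(x,y)+\Theta(y,x)=1$. This gives the identity
\[
I=\int|w|\,W\ud\n-\frac12\iint\psi_r(x-y)w(x)w(y)\ud\n(x)\ud\n(y),
\]
where
\[
W(x)=\int_{\Omega\setminus L_0}\psi_r(x-y)\Theta(x,y)\ud\n(y)\ \text{ if }x\notin L_0,\qquad
W(x)=\int_{L_0}\psi_r(x-y)\Theta(y,x)\ud\n(y)\ \text{ if }x\in L_0 .
\]
So $2W(x)$ is at least the $\n$-measure of the set of points $y$ in the phase of $x$ with $|x-y|\le r/2$ and $|\hat\varphi(y)|\le|\hat\varphi(x)|$. If $\dist(x,S_0)\ge2r_0$ and $r$ is small, this set is $\Omega\cap\overline B(x,r/2)$, whose measure is $\gtrsim r^d$. Otherwise, tubular coordinates show that its measure is $\gtrsim r^{d-1}\min(r,\dist(x,S_0))$. As $\Omega$ is bounded, $W\gtrsim r^d\dist(\cdot,S_0)$ in both cases.

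The double integral is at most $C_r\|w\n\|_*^2$, since $\psi_r$ is smooth. With \eqref{Iup} we obtain
$\ms V[\chi]\lesssim r\,\ms R[\chi]+\ell+C_r\|w\n\|_*^2$. We choose $r$ small and $\ell_\delta=r$.
\end{proof}

The chain of points in Step 2 is an ordered version of a standard device for comparing nonlocal perimeters at two scales; see for instance \cite{EO}.

\subsection{The modulated energy of the interface}

We modulate the energy of the interface by the pressure:
\[
\ms I=\sigma(\ms P-\ms A)-\int P\ud(\rho-\one_{L_t}\n),\qquad
\ms I'=\sigma\Big(\ms P'-\frac{\mathrm d\ms A}{\mathrm dt}\Big)-\int\Dt P\ud(\rho-\one_{L_t}\n).
\]
Thus $\ms I'$ would be the time derivative of $\ms I$ if all particles moved with the velocity $U$. We also set
\[
\ms M=\|\rho-\one_{L_t}\n\|_*^2,\qquad
\ms B=\int\min(1,\dist(x,L_t))\ud\rho+\int\min(1,\dist(x,\Omega\setminus L_t))\ud\eta .
\]

\begin{prop}\label{p:key}
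Assume \eqref{scale} with $c_0$ small enough if $\sigma>0$, and \eqref{RT} if $\sigma=0$. There is a constant $\Lambda$ such that
\[
\ms B+|\ms I|+|\ms I'|\lesssim\ms I+\tfrac12\ms C+\Lambda(\ms M+\eps+\ell).
\]
\end{prop}

\begin{proof}
Take $\chi$ from Lemma~\ref{l:chi}, and write $\ms R,\ms V$ for $\ms R[\chi],\ms V[\chi]$. Note that $\ms B\le\ms V+\|q\|_*$.

Let $\sigma>0$ and $e=\ell+\ell^{-2}\|q\|_*+\ell^{-d-3}\|q\|_*^2$. By \eqref{q} and \eqref{scale}, $\|q\|_*^2\lesssim c_0\ell^{d+3}\ms C$. Since $d\ge2$, this gives
\begin{equation}\label{e}
e\lesssim\ell+c_0\ms C .
\end{equation}
Lemmas~\ref{l:chi} and~\ref{l:H}, with \eqref{calib} and \eqref{area}, yield
\begin{equation}\label{PA}
\ms P-\ms A=\ms R+\int wH\ud\n+O(e),\qquad
\ms P'-\frac{\mathrm d\ms A}{\mathrm dt}=\int w\,\Dt H\ud\n+O(\ms R+e).
\end{equation}
By \eqref{YL} and Lemma~\ref{l:poinc}, we then have
\[
|\ms I-\sigma\ms R|\lesssim\ms V+e,\qquad|\ms I'|\lesssim\ms R+\ms V+e,\qquad
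\ms V\le\delta\ms R+C_\delta(\ms M+e).
\]
Fix $\delta$ so small that the first and third inequalities give $\frac\sigma2\ms R\le\ms I+O(\ms M+e)$. Then, for some constant $C_1$,
\[
\ms B+|\ms I|+|\ms I'|\lesssim\ms R+\ms V+e\lesssim\ms I+C_1(\ms M+e).
\]
We conclude by \eqref{e}, taking $c_0\le\ell_\delta$ small enough.

Let $\sigma=0$. By \eqref{RT} and Lemma~\ref{l:ext}, $-Pw\gtrsim|w|\dist(\cdot,S_t)$ in $\Omega$. So $\ms V+\|q\|_*\lesssim\ms I+C_1\|q\|_*$ for some $C_1$. By \eqref{YL}, $|\ms I|+|\ms I'|\lesssim\ms V+\|q\|_*$. Finally, \eqref{q} gives $C_1\|q\|_*\le\frac12\ms C+O(\eps)$.
\end{proof}

\section{Asymptotic analysis}\label{s:dyn}

\subsection{A priori estimates}

The force in \eqref{N} is $-m_i\nabla G(x_i)-N\nabla_{x_i}(\ms C+\sigma\ms P)$. The energy
\[
\frac1N\sum_im_i\Big(\frac{|v_i|^2}2+G(x_i)\Big)+\ms C+\sigma\ms P
\]
is therefore conserved. It is nonincreasing when \eqref{fric} is added. It bounds the velocities and, by \eqref{Flow}, prevents collisions. Solutions issued from distinct positions are thus global.

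We set $u_i=v_i-U(t,x_i)$. Let $\psi$ be a smooth $1$-Lipschitz function with $|\psi|\le1$, and let $\psi_s=\psi\circ X_t\circ X_s^{-1}$ for $0\le s\le t$. Then $\int_{L_s}\psi_s\ud\n$ does not depend on $s$, while
\[
\frac{\mathrm d}{\mathrm ds}\int\psi_s\ud\rho=\frac1N\sum_{i\in I_h}u_i\cdot\nabla\psi_s(x_i)=O(\ms K^{1/2}).
\]
Only heavy particles appear here. Hence, uniformly in $\mu$,
\begin{equation}\label{M}
\ms M(t)\lesssim\ms M(0)+\int_0^t\ms K\ud s .
\end{equation}

\subsection{The modulated energy and the proof of Theorem~\ref{t:euler}}

We define
\[
\ms H=\ms K+\ms C+\ms I,\qquad\ms G=\ms H+(\Lambda+1)(\ms M+\eps+\ell).
\]
The function $\ms H$ need not be positive. However, Proposition~\ref{p:key} shows that
\begin{equation}\label{coer}
\ms K+\ms C+\ms B+|\ms I|+|\ms I'|+\ms M+\eps+\ell\lesssim\ms G .
\end{equation}
Newton's equations give
\[
\frac{\mathrm d\ms K}{\mathrm dt}=-\sum_iu_i\cdot\nabla_{x_i}(\ms C+\sigma\ms P)-\frac1N\sum_im_iu_i\cdot\big(\Dt U+\nabla G+u_i\cdot\nabla U\big)(x_i).
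\]
Writing $v_i=U(x_i)+u_i$, we also have
\[
\frac{\mathrm d}{\mathrm dt}(\ms C+\ms I)=\ms C'+\ms I'+\sum_iu_i\cdot\nabla_{x_i}(\ms C+\sigma\ms P)-\frac1N\sum_{i\in I_h}u_i\cdot\nabla P(x_i).
\]
The stiff forces cancel in the sum. With
\[
Z_h=\Dt U+\nabla G+\nabla P,\qquad Z_l=\mu(\Dt U+\nabla G),
\]
and $s(i)\in\{h,l\}$ the species of $i$, we obtain
\begin{equation}\label{dH}
\frac{\mathrm d\ms H}{\mathrm dt}=\ms C'+\ms I'-\frac1N\sum_im_iu_i\cdot(u_i\cdot\nabla U)(x_i)-\frac1N\sum_iu_i\cdot Z_{s(i)}(x_i).
\end{equation}
The first three terms are $O(\ms G)$, by Lemma~\ref{l:coul} and \eqref{coer}. The field $Z_h$ is bounded and Lipschitz, and it vanishes on $L_t$ by \eqref{FE}. So $\int|Z_h|^2\ud\rho\lesssim\ms B$, and the heavy particles contribute $O(\ms K+\ms B)$ to the last sum. For a light particle, $|u_i\cdot Z_l|\lesssim\mu|u_i|^2+\mu$. Therefore $\frac{\mathrm d}{\mathrm dt}\ms H\lesssim\ms G+\mu$. Together with \eqref{M}, this gives
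\[
\ms G(t)\lesssim\ms G(0)+\mu+\int_0^t\ms G\ud s .
\]
Since $\ms E(0)\le1$, we have $\ms G(0)\lesssim\ms E(0)+\eps+\ell$. Gr\"onwall's lemma yields
\[
\sup_{0\le t\le T}\ms G(t)\lesssim\ms E(0)+\eps+\mu+\ell .
\]
Finally $\sigma|\ms P-\ms A|\lesssim|\ms I|+\ms M^{1/2}$, so $\ms E\lesssim\ms G+\ms G^{1/2}$. This proves \eqref{main}.

Items i) and iii) follow, using \eqref{q} for $\eta$. For ii), let $\psi(x,v)$ be bounded and Lipschitz. Then $\frac1N\sum_{i\in I_h}\psi(x_i,v_i)$ differs from $\int\psi(x,U)\ud\rho$ by $O(\ms K^{1/2})$, and the latter differs from $\int_{L_t}\psi(x,V)\ud\n$ by $O(\ms M^{1/2})$. \qed

\subsection{Well-prepared data}

\begin{prop}\label{p:data}
Let $N\to\infty$ and $\eps\to0$, with $\eps N^{2/3}\to\infty$ if $d=3$ and $\eps N/\ln N\to\infty$ if $d=2$. If $\sigma>0$, let $\ell\to0$ and assume \eqref{scale}. Take $\lfloor N\int_{L_0}\n\rfloor$ heavy particles. Draw the positions independently, with law proportional to $\one_{L_0}\n$ for the heavy particles and to $\one_{\Omega\setminus L_0}\n$ for the light ones, and set $v_i=U(0,x_i)$. Then $\ms E(0)\to0$ in probability.
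\end{prop}

\begin{proof}
We have $\ms K=0$, and $\ms M\to0$ by the law of large numbers. The laws $n_i$ of the $x_i$ are uniformly bounded, and their average $\bar n$ satisfies $\|\bar n-\n\|_\infty\lesssim1/N$. The expectation of the double integral in \eqref{F} is
\[
\iint\Gamma(x-y)\ud(\bar n-\n)^{\otimes2}-\frac1{N^2}\sum_i\iint\Gamma(x-y)\ud n_i^{\otimes2}=O(1/N).
\]
Since $\Phi_{\rm e}(x_i)=0$, the expectation of $\ms C\ge0$ tends to $0$.

Let $\sigma>0$. In $\ms R[\one_{L_0}]$ only pairs at distance $\gtrsim1$ contribute, so $\ms R[\one_{L_0}]=O(\ell)$. By \eqref{calib} and \eqref{area}, $\ms P[\one_{L_0}]=\ms A+O(\ell)$. The expectation of $\ms P$ is $(1+O(1/N))\ms P[\one_{L_0}]$, and tends to $\ms A$. By \eqref{PA}, $(\ms A-\ms P)_+\lesssim\ms M^{1/2}+e$ tends to $0$ in probability, and it is bounded by $\ms A$. Hence $\ms P\to\ms A$ in $L^1$.
\end{proof}

\subsection{The Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems}

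The same argument applies to the two-species version of the kinetic models of \cite{BCGM}:
\begin{equation}\tag{VFP}\label{VFP}
\partial_tf_s+v\cdot\nabla_xf_s-\nabla_x\Big(G+\frac{\Phi_s}{m_s}\Big)\cdot\nabla_vf_s=\gamma\nabla_v\cdot\Big(vf_s+\frac\theta{m_s}\nabla_vf_s\Big),\qquad s\in\{h,l\}.
\end{equation}
Here $\gamma\ge0$ is fixed, $0\le\theta\le1$, $m_h=1$ and $m_l=\mu$. The densities $\rho=\int f_h\ud v$ and $\eta=\int f_l\ud v$ have total mass one, and
\[
\Phi_h=\tfrac1\eps\big(\Phi_{\rm ext}+\Gamma\star(\rho+\eta)\big)+\sigma K\star\eta,\qquad
\Phi_l=\tfrac1\eps\big(\Phi_{\rm ext}+\Gamma\star(\rho+\eta)\big)+\sigma K\star\rho .
\]
We consider nonnegative classical solutions which decay fast enough at infinity to justify integrations by parts. We define $\ms E$ as before, with $\ms F=\frac12\int|\nabla\Gamma\star q|^2$ and $\ms K=\frac12\sum_sm_s\iint|v-U|^2f_s$.

\begin{theorem}
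Add the term $-\gamma V$ to the right-hand side of the first equation of \eqref{FE}. Under the assumptions of Theorem~\ref{t:euler}, such solutions of \eqref{VFP} satisfy $\sup_{[0,T]}\ms E\le C(\ms E(0)+\eps+\mu+\ell+\theta)^{1/2}$.
\end{theorem}

\begin{proof}
The bounds \eqref{q} and $|\ms C'|\lesssim\ms C$ follow from the proof of Lemma~\ref{l:coul} with $a=0$ and $h=\Gamma\star q$. The rest of Section~\ref{s:static} only uses that $\rho$ and $\eta$ are nonnegative measures satisfying \eqref{q}. The relations \eqref{M} and \eqref{dH} hold with integrals in place of sums, except that the Fokker--Planck operator adds to \eqref{dH} the quantity
\[
-2\gamma\ms K-\gamma\sum_sm_s\iint(v-U)\cdot Uf_s\ud v\ud x+\gamma\theta d .
\]
The middle term amounts to adding $\gamma m_sU$ to $Z_s$, after which $Z_h$ again vanishes on $L_t$. So $\frac{\mathrm d}{\mathrm dt}\ms H\lesssim\ms G+\mu+\theta$, and we conclude as before.
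\end{proof}

\section{Asymptotic analysis of the system with friction}\label{s:ns}

We now prove Theorem~\ref{t:ns}. Since $V$ is continuous, $[\nabla V]=c\otimes\nu$ for some vector $c$, and incompressibility gives $c\cdot\nu=0$. The tangential part of the stress condition then gives $c=0$. Thus $U=V$ is bounded in $W^{2,\infty}(\X)$, and $-[p]=\sigma\kappa$. Let $P_h$ and $P_l$ be smooth extensions of $p$ from $L_t$ and from its complement. Then $P=P_h-P_l$ equals $\sigma\kappa$ on $S_t$.

\subsection{The modulated energy}

We first check that Section~\ref{s:static} still applies. Regularity of $U$ beyond $W^{2,\infty}$ was used only for Lemma~\ref{l:H} and \eqref{YL}. The flow is smooth on the closure of each phase. So $\zeta$, which equals $1$ near $S_t$, is smooth, and $\varphi$ coincides on the closure of each phase with a smooth function $\varphi^\pm$. For $r_0$ small, $\varphi^\pm$ has a nonzero gradient and the same sign as $\varphi$ on the support of $\zeta$. For $x$ in the corresponding closed phase, replacing $\varphi$ by $\varphi^\pm$ then leaves $A(x,\cdot)$ unchanged.

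Lemma~\ref{l:H} therefore applies on each side of $S_t$. The function $H$ is smooth on each side and equals $\kappa$ on $S_t$, and \eqref{YL} and \eqref{area} hold. Consequently Propositions~\ref{p:key} and~\ref{p:data}, and the bounds \eqref{M} and \eqref{coer}, remain valid. The assumption on $\eps$ and \eqref{q} give
\begin{equation}\label{q2}
\|q\|_*\lesssim\ell^{d+2}(c_0\ms C)^{1/2}.
\end{equation}

To account for the pressure in the light fluid, we set $\widetilde{\ms H}=\ms H-\int P_l\ud q$. By \eqref{q2} and \eqref{coer}, $|\widetilde{\ms H}-\ms H|\le\frac12\ms G$ for $c_0$ small. The derivative of the new term is $-\int\Dt P_l\ud q-\frac1N\sum_iu_i\cdot\nabla P_l(x_i)$, where the integral is $O(\|q\|_*)=O(\ms G)$.

The friction adds to \eqref{dH} the quantity
\[
-\ms D+\frac\lambda{N\ell^2}\sum_iu_i\cdot\int k_\ell(x_i-y)\big(V(y)-V(x_i)\big)\ud(\rho+\eta)(y),
\]
where
\[
\ms D=\frac\lambda{2N^2\ell^2}\sum_{i,j}k_\ell(x_i-x_j)|u_i-u_j|^2 .
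\]
The function $y\mapsto\ell^{-2}k_\ell(x-y)(V(y)-V(x))$ has $W^{1,\infty}$ norm $O(\ell^{-d-2})$. By \eqref{q2}, its integral against $\rho+\eta$ equals $\Delta_\ell V(x)+O(\ms C^{1/2})$, where $\Delta_\ell V(x)$ denotes its integral against $\mathrm dy$. Altogether,
\[
\frac{\mathrm d\widetilde{\ms H}}{\mathrm dt}+\ms D=O(\ms G)-\frac1N\sum_iu_i\cdot\Big(m_i(\Dt V+\nabla G)+\nabla P_{s(i)}-\lambda\Delta_\ell V\Big)(x_i).
\]
The bracket is bounded, because $V\in W^{2,\infty}$ and $k$ is even. By \eqref{NS} and Taylor's formula, it is $O(\ell)$ if the ball $B(x_i,\ell)$ lies in the phase of the species of $i$. Let $I_*$ be the set of the other indices. As $\mu$ is fixed, $\frac1N\sum_i|u_i|^2\lesssim\ms K$, and we arrive at
\begin{equation}\label{dH2}
\frac{\mathrm d\widetilde{\ms H}}{\mathrm dt}+\ms D\lesssim\ms G+\frac1N\sum_{i\in I_*}|u_i| .
\end{equation}

\subsection{The misplaced particles}

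The last term comes from the jump of $\Delta V$ across the interface. We absorb it in the dissipation, by a discrete version of a trace argument of \cite{FH}.

\begin{lem}\label{l:trace}
We have $\displaystyle\frac1N\sum_{i\in I_*}|u_i|\lesssim(\ms B+\ms C+\ell)^{1/2}(\ms K+\ms D)^{1/2}$.
\end{lem}

\begin{proof}
If $\ms C\ge1$ this follows from the Cauchy--Schwarz inequality. Assume $\ms C\le1$. Let $\omega_\ell=\ell^{-d}\omega(\cdot/\ell)$, where $\omega\ge0$ is a smooth mollifier supported in $B(0,1/4)$. By \eqref{q2}, the function $n_\ell=\omega_\ell\star(\rho+\eta)$ takes its values in $[\frac12,2]$, and $k_\ell\star(\rho+\eta)\lesssim1$. In particular $(\rho+\eta)(B(x,\ell/4))\lesssim\ell^d$. Define
\[
\bar u(x)=\frac1{Nn_\ell(x)}\sum_j\omega_\ell(x-x_j)u_j,\qquad
E(x)=\frac1N\sum_{|x_i-x|<\ell/4}|u_i-\bar u(x)|^2 .
\]
Jensen's inequality gives $\|\bar u\|_{L^2}^2\lesssim\ms K$ and
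\[
\int E\ud x\le\frac2{N^2}\sum_{|x_i-x_j|<\ell/2}|u_i-u_j|^2\lesssim\ell^{d+2}\ms D .
\]
Moreover $\nabla\bar u=\frac1{Nn_\ell}\sum_j(u_j-\bar u)\otimes\nabla\omega_\ell(\cdot-x_j)$, so $|\nabla\bar u|^2\lesssim\ell^{-d-2}E$. Thus $\|\bar u\|_{H^1}^2\lesssim\ms K+\ms D$.

Let $g=\frac1N\sum_{i\in I_*}\omega_\ell(\cdot-x_i)$, so that $0\le g\le2$. A particle of $I_*$ is either in the wrong phase or within distance $\ell$ of $S_t$. Hence $\int g\dist(\cdot,S_t)\lesssim\ms B+\ell$. We have
\[
\frac1N\sum_{i\in I_*}|u_i|\le\int g|\bar u|\ud x+\frac1N\sum_i\int\omega_\ell(x-x_i)|u_i-\bar u(x)|\ud x\le\int g|\bar u|\ud x+O(\ell\ms D^{1/2}).
\]
It remains to show that $\int g|\bar u|\lesssim(\int g\dist(\cdot,S_t))^{1/2}\|\bar u\|_{H^1}$. Outside a tubular neighborhood of $S_t$ of fixed width, this is the Cauchy--Schwarz inequality. Inside, let $\tau$ be the normal coordinate. On each normal segment, $0\le g\le2$ gives $(\int g\ud\tau)^2\lesssim\int g|\tau|\ud\tau$, while $\sup_\tau|\bar u|^2\lesssim\int(|\bar u|^2+|\partial_\tau\bar u|^2)\ud\tau$. We integrate over $S_t$ and use the Cauchy--Schwarz inequality again.
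\end{proof}

By Lemma~\ref{l:trace}, \eqref{coer} and Young's inequality, \eqref{dH2} becomes $\frac{\mathrm d}{\mathrm dt}\widetilde{\ms H}+\frac12\ms D\lesssim\ms G$. We combine this with \eqref{M} and $|\widetilde{\ms H}-\ms H|\le\frac12\ms G$ to get $\ms G(t)\lesssim\ms G(0)+\int_0^t\ms G$. Since $\eps\le\ell$, Gr\"onwall's lemma gives $\ms G\lesssim\ms E(0)+\ell$ on $[0,T]$. The proof ends like that of Theorem~\ref{t:euler}. The argument for ii) now applies to both species, because $\mu$ is fixed. \qed

\appendix
\section{Extension of the velocity and of the pressure}

\begin{lem}\label{l:ext}
A smooth solution $(V,p)$ of \eqref{FE} has a smooth compactly supported extension $(U,P)$ to $[0,T]\times\X$ satisfying \eqref{U}. If $\sigma=0$ and \eqref{RT} holds, one can take $P\le-c'\dist(\cdot,S_t)$ in $\Omega\setminus L_t$, for some $c'>0$.
\end{lem}

\begin{proof}
Since $S_t$ does not meet $\partial\Omega$, each component of $\partial\Omega$ is either contained in $\overline{L_t}$ for all $t$, or disjoint from it for all $t$. Extend $V$ to a smooth compactly supported field $\tilde U$ which vanishes near the components of the second kind. Then $\tilde U$ is tangent to $\partial\Omega$, and its flow $\tilde X_t$ maps $O_0$ onto $O_t$, where $O_t=\Omega\setminus\overline{L_t}$.

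The function $g=\nabla\cdot(\n\tilde U)$ vanishes on $L_t$, vanishes to infinite order on $\partial O_t$, and satisfies $\int_{O_t}g=\int_\Omega g=0$. Hence $\tilde g=(g\circ\tilde X_t)\det D\tilde X_t$ has zero mean on $O_0$, and is a smooth function of $t$ with values in $H^j_0(O_0)$ for every $j$.

We use Bogovski\u\i's operator $\mathcal B$ on the connected smooth domain $O_0$ \cite{BS}. It is a linear right inverse of the divergence which, for every $j$, maps the mean-zero functions of $H_0^j(O_0)$ boundedly into $H_0^{j+1}(O_0)^d$. Its construction, by a finite cover with star-shaped sets, applies on a torus as well. Extend $\mathcal B\tilde g$ by zero and set
\[
W=\Big(\frac{D\tilde X_t\,\mathcal B\tilde g}{\det D\tilde X_t}\Big)\circ\tilde X_t^{-1}.
\]
This field is smooth and supported in $\overline{O_t}$, and $\nabla\cdot W=g$ in $\Omega$ by Piola's identity. We take $U=\tilde U-W/\n$ in $\Omega$ and $U=\tilde U$ outside.

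For $P$ we take any smooth compactly supported extension of $p$. If $\sigma=0$ and \eqref{RT} holds, then $P=0$ and $\partial_\nu P\le-c$ on $S_t$. So the required bound holds in $O_t$ within some fixed distance of $S_t$. We obtain it everywhere by subtracting a large multiple of a smooth compactly supported nonnegative function which vanishes on $L_t$ and is positive on the closure of the rest of $O_t$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALPHA} G.~B. Andresen et al., Centrifugal separation and equilibration dynamics in an electron-antiproton plasma, \emph{Phys. Rev. Lett.} 106 (2011), 145001.
\bibitem{BCGM} J.~Barr\'e, D.~Chiron, T.~Goudon, N.~Masmoudi, From Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems to incompressible Euler equations: the case with finite charge, \emph{J. \'Ec. polytech. Math.} 2 (2015); arXiv:1502.07890.
\bibitem{BELM} S.~Bastea, R.~Esposito, J.~L. Lebowitz, R.~Marra, Sharp interface motion of a binary fluid mixture, \emph{J. Stat. Phys.} 124 (2006).
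\bibitem{BCY} I.~Ben Porat, G.-Q. Chen, D.~Yuan, Supercritical mean-field limit for magnetized Hamiltonian dynamic, arXiv:2609.00598.
\bibitem{BS} W.~Borchers, H.~Sohr, On the equations rot $v=g$ and div $u=f$ with zero boundary conditions, \emph{Hokkaido Math. J.} 19 (1990).
\bibitem{Bre} Y.~Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, \emph{Comm. Partial Differential Equations} 25 (2000).
\bibitem{Cab} X.~Cabr\'e, Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory, arXiv:1905.10790.
\bibitem{CS} D.~Coutand, S.~Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, \emph{J. Amer. Math. Soc.} 20 (2007).
\bibitem{CuS} F.~Cucker, S.~Smale, Emergent behavior in flocks, \emph{IEEE Trans. Automat. Control} 52 (2007).
\bibitem{DHM} Y.~Deng, Z.~Hani, X.~Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.
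\bibitem{EO} S.~Esedo\=glu, F.~Otto, Threshold dynamics for networks with arbitrary surface tensions, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{FH} J.~Fischer, S.~Hensel, Weak-strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020).
\bibitem{ATRAP} G.~Gabrielse et al., Centrifugal separation of antiprotons and electrons, \emph{Phys. Rev. Lett.} 105 (2010), 213002.
\bibitem{HKI} D.~Han-Kwan, M.~Iacobelli, From Newton's second law to Euler's equations of perfect fluids, \emph{Proc. Amer. Math. Soc.} 149 (2021).
\bibitem{HRS} E.~Hess-Childs, M.~Rosenzweig, S.~Serfaty, A sharp commutator estimate for all Riesz modulated energies, preprint (2025).
\bibitem{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru, M.~A. Taylor, Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations, arXiv:2309.05625.
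\bibitem{KPW} M.~K\"ohne, J.~Pr\"uss, M.~Wilke, Qualitative behaviour of solutions for the two-phase Navier--Stokes equations with surface tension, \emph{Math. Ann.} 356 (2013).
\bibitem{Lannes} D.~Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005).
\bibitem{LS} T.~Lebl\'e, S.~Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{Mas} N.~Masmoudi, From Vlasov--Poisson system to the incompressible Euler system, \emph{Comm. Partial Differential Equations} 26 (2001).
\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).
\bibitem{Pag} V.~Pagliari, Halfspaces minimise nonlocal perimeter: a proof via calibrations, arXiv:1905.00623.
\bibitem{Ros} M.~Rosenzweig, On the rigorous derivation of the incompressible Euler equation from Newton's second law, \emph{Lett. Math. Phys.} 113 (2023).
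\bibitem{Survey} M.~Rosenzweig, Commutators, mean-field, and supercritical mean-field limits for Coulomb/Riesz gases, arXiv:2603.02169.
\bibitem{RS} M.~Rosenzweig, S.~Serfaty, The Lake equation as a supercritical mean-field limit, arXiv:2408.14642.
\bibitem{Ser} S.~Serfaty, Mean field limit for Coulomb-type flows (appendix with M.~Duerinckx), \emph{Duke Math. J.} 169 (2020).
\bibitem{Wu} S.~Wu, Well-posedness in Sobolev spaces of the full water wave problem in 3-D, \emph{J. Amer. Math. Soc.} 12 (1999).
\end{thebibliography}

\end{document}
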